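\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}
\title[Maximal curves of every genus]{Maximal curves of every genus\\ in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11G20, 14G15; Secondary 14H25, 11T23}
\maketitle

\begin{abstract}
Let $q$ be an even power of $2$. We show that there is a curve of genus $g$ over $\F_q$ attaining the Hasse--Weil upper bound as soon as $q\ge 2^{52g}$. This determines $N_q(g)$ for every genus and every sufficiently large square $q$ in characteristic two. The curves are first built over $\F_q((t))$ from Artin--Schreier covers placed on discs of different radii, and a local-to-global principle then gives curves over $\F_q$.
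\end{abstract}

Let $p$ be a prime and $q$ a power of $p$. By a curve we mean a smooth, projective, geometrically connected one. A curve $C$ of genus $g$ over $\F_q$ satisfies the Hasse--Weil bound
$$|\#C(\F_q)-q-1|\le 2g\sqrt q .$$
It is \emph{maximal} if it has $q+1+2g\sqrt q$ rational points, and \emph{minimal} if it has $q+1-2g\sqrt q$. For $g\ge1$, either equality forces $q$ to be a square. Let $N_q(g)$ be the largest number of rational points on a curve of genus $g$ over $\F_q$. Serre asked whether, for fixed $g$, the number $N_q(g)$ stays within a bounded distance of $q+1+2g\sqrt q$ as $q$ varies (\cite{Se}; see also \cite{BHLR}). We consider the sharpest form of this question:

\smallskip
Given $p$ and $g$, is there a maximal curve of genus $g$ over $\F_q$ for every sufficiently large even power $q$ of $p$?
\smallskip

The answer is yes for $g\le2$, where $N_q(g)$ is known for all $q$ (see \cite{Se}). In genus $3$, Nart and Ritzenthaler \cite{NR} gave a positive answer for $p=2$, and Ibukiyama \cite{Ib} treated the odd powers of $p^2$ for odd $p$. Many maximal curves of special genera are known. Among them are the quotients of Hermitian curves \cite{GSX}, and certain Artin--Schreier curves and their fibre products (\cite{GV1}, \cite{GV3}, \cite{CO}, \cite{BHM}). For an arbitrary genus, Bergstr\"om, Howe, Lorenzo Garc\'{\i}a and Ritzenthaler \cite{BHLR} deduce from the theory of Katz and Sarnak that $N_q(g)\ge q+1+(2g-o(1))\sqrt q$ as $q\to\infty$.

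A maximal curve is supersingular. Van der Geer and van der Vlugt \cite{GV2} constructed supersingular curves of every genus for $p=2$ and, for odd $p$, of every genus whose digits in base $p$ are $0$ or $(p-1)/2$. A supersingular curve becomes minimal over some finite field, but it need not become maximal over any. Moreover, the quadratic twist that exchanges the two properties is only available for hyperelliptic curves. To our knowledge, no characteristic was known in which maximal curves of every genus exist, even with the field allowed to depend freely on the genus. We prove the following result.

\begin{mainthm}
Let $g\ge1$, and let $q$ be an even power of $p$. Assume one of the following:
\begin{enumerate}
\item $p=2$ and $q\ge2^{52g}$;
\item $p$ is odd, every digit of $g$ in base $p$ is $0$ or $(p-1)/2$, and $q$ is sufficiently large in terms of $p$ and $g$.
\end{enumerate}
Then there exist a maximal curve and a minimal curve of genus $g$ over $\F_q$. In particular,
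$$N_q(g)=q+1+2g\sqrt q .$$
\end{mainthm}

So in characteristic two the question has a positive answer in every genus. Put differently, every integer $g\le n/26$ is the genus of a maximal curve over $\F_{4^n}$. The constant has not been optimized. We obtain nothing on Serre's question for non-square $q$, nor for the other genera in odd characteristic.

The curves that we use are the fibre products of \cite{GV2}. Such a curve is given by an $r$-dimensional linear system of quadratic forms. It is maximal when each of the $p^r-1$ nonzero forms has the largest possible radical and the right sign. The number of these conditions is in general far greater than the number of coefficients. Over $\F_q((t))$ they can nevertheless all be met: we place the $r$ generators on discs of different radii, so that every linear combination is dominated by a single generator. The resulting point shows that a suitable parameter variety is geometrically irreducible, and this variety then has points over $\F_q$ when $q$ is large. This use of a point over a complete field comes from patching methods in inverse Galois theory (\cite{Ha}, \cite{Po}).

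The first part recalls the link between Artin--Schreier curves and quadratic forms, and treats a single form. The second contains the gluing construction and a local-global principle for supersingular families. These two parts suffice for all large $q$, in any characteristic. In the third part we obtain the explicit bound for $p=2$ and complete the proof of the theorem.

\medskip
The following notation is used throughout.
\begin{itemize}
\item $q=p^{2n}$, $F=\F_q$, $k$ is an algebraic closure of $F$, and $K=F((t))$.
\item $\Tr:F\to\F_p$ is the trace, and $\psi(x)=\exp(2\pi i\Tr(x)/p)$.
\item For $f\in F[x]$, we put $S(f)=\sum_{x\in F}\psi(f(x))$.
\item For $\varepsilon=\pm1$, a curve of genus $g$ over $F$ is \emph{$\varepsilon$-extremal} if it has $q+1+2\varepsilon g\sqrt q$ rational points. This means that all its Frobenius eigenvalues equal $-\varepsilon\sqrt q$.
\end{itemize}

\section{Artin--Schreier curves and quadratic forms}

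\subsection{Definitions and recollections}
The letter $h$ denotes an integer, with $h\ge0$ if $p$ is odd and $h\ge1$ if $p=2$.

\begin{defn}
A {\bf form of level at most $h$} over an $\F_p$-algebra is a polynomial
$$f=\sum_{j=0}^h a_jx^{p^j+1}.$$
It has {\bf level $h$} if $a_h$ is invertible. For $f$ of level $h$ over a field, $C_f$ denotes the curve with affine equation $y^p-y=f(x)$.
\end{defn}

The curve $C_f$ has genus $(p-1)p^h/2$ and one point at infinity. The curves $C_f$ form a smooth projective family over the space of forms of level $h$. Indeed, $p^h+1$ is prime to $p$, so \'etale locally along $x=\infty$ there is a coordinate $\xi$ with $f=\xi^{-(p^h+1)}$. Over a finite field, $C_f$ is supersingular (\cite{GV1}; see also \cite{BHM}). Over $F$ we have
\begin{equation}\label{count}
\#C_f(F)=q+1+\sum_{\lambda\in\F_p^*}S(\lambda f).
\end{equation}

To a form $f$ of level $h$ we attach the additive polynomial
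$$E_f(x)=\sum_{j=0}^h\Bigl(a_j^{p^h}x^{p^{h+j}}+a_j^{p^{h-j}}x^{p^{h-j}}\Bigr).$$
It has degree $p^{2h}$, and its leading coefficient and its derivative are invertible. Over a field, its roots therefore form an $\F_p$-vector space $W_f$ of dimension $2h$. Over a perfect field we have $E_f=A_f^{p^h}$, where
$$A_f(x)=\sum_{j=0}^h\Bigl(a_jx^{p^j}+(a_jx)^{p^{-j}}\Bigr).$$
If $\tilde f(x)=f(\mu x)$ with $\mu\ne0$, then $A_{\tilde f}(x)=\mu A_f(\mu x)$, and so
\begin{equation}\label{scale}
W_{\tilde f}=\mu^{-1}W_f .
\end{equation}
For $p=2$, the polynomial $E_f$ does not depend on $a_0$.

Suppose that $f$ has coefficients in $F$. Then $\Tr f$ is a quadratic form on the $\F_p$-vector space $F$, with polar form
$$B_f(x,w)=\Tr\bigl(f(x+w)-f(x)-f(w)\bigr)=\Tr\bigl(xA_f(w)\bigr).$$
The radical of $B_f$ is $W_f\cap F$, and $\Tr f$ is additive on it. Expanding the square gives
\begin{equation}\label{square}
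|S(f)|^2=q\sum_{w\in W_f\cap F}\psi(f(w)).
\end{equation}
Hence $|S(f)|=p^h\sqrt q$ if and only if $W_f\subset F$ and $\Tr f$ vanishes on $W_f$.

\subsection{Extremal curves of a given level}

\begin{lem}\label{single}
Suppose that $h<n$, and let $\varepsilon=\pm1$. There is a form $f$ of level $h$ over $F$ such that $S(\lambda f)=\varepsilon p^h\sqrt q$ for all $\lambda\in\F_p^*$. In particular, $C_f$ is $\varepsilon$-extremal and $W_f\subset F$.
\end{lem}

\begin{proof}
The last assertion follows from \eqref{count} and \eqref{square}. We prove the first by induction on $h$.

Let $p$ be odd and $h=0$. The Gauss sum $S(x^2)$ equals $\pm\sqrt q$, since $q\equiv1\bmod4$. The sum $S(ax^2)$ equals $S(x^2)$ or $-S(x^2)$ according as $a\in F^*$ is a square or not. Every $\lambda\in\F_p^*$ is a square in $F$, so $f=ax^2$ works for a suitable $a$.

Let $p=2$ and $h=1$. We have $W_{x^3}=\F_4\subset F$ and $\Tr(1)=0$, so $S(x^3)=\pm2\sqrt q$. As $q>4$, the function $\psi(c^3)$ takes both values $\pm1$ on $F$. The substitution $x\mapsto x+c$ gives
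$$S(x^3)=\psi(c^3)\,S\bigl(x^3+(c+c^4)x^2\bigr),$$
so both signs occur.

Now let $f$ be a solution of level $h$, with $h+1<n$. By \eqref{square}, $\Tr f$ induces a nondegenerate quadratic form on $F/W_f$. This space has dimension $2n-2h\ge4$, so there is $v\in F\setminus W_f$ with $\Tr f(v)=0$. Let $H$ be the hyperplane $\{x\in F: B_f(x,v)=0\}$; it contains $v$. For $s\in\F_p$ we have
$$\Tr f(x+sv)=\Tr f(x)+sB_f(x,v).$$
The cosets of $\F_pv$ outside $H$ therefore contribute $0$ to $S(\lambda f)$, and
$$S(\lambda f)=\sum_{x\in H}\psi(\lambda f(x)).$$
Write $H=\{x:\Tr(x/\mu)=0\}$ with $\mu\in F^*$. The polynomial $P=\mu(x^p-x)$ maps $F$ onto $H$, with fibres of size $p$. Thus $S(\lambda f\circ P)=pS(\lambda f)$. Moreover
$$(x^p-x)^{p^j+1}=x^{p^{j+1}+p}-x^{p^{j+1}+1}-x^{p^j+p}+x^{p^j+1}.$$
Replacing a monomial $\alpha x^{pm}$ by $\alpha^{1/p}x^m$ does not change traces. Such replacements turn $f\circ P$ into a form of level at most $h+1$. Its coefficient of $x^{p^{h+1}+1}$ is $-a_h\mu^{p^h+1}$ if $h\ge1$, and $-2a_0\mu^2$ if $h=0$. It is nonzero, so this form is a solution of level $h+1$.
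\end{proof}

\begin{rem}
Extremal curves of the shape $C_f$ are classical; see \cite{GV1}, \cite{CO} and \cite{BHM}. We have included a proof in order to have both signs over every large field of square order, with no constant term in $f$.
\end{rem}

\subsection{Fibre products}\label{fibre}
We recall the construction of \cite{GV2}. From now on, $g$ is a positive integer of the form
\begin{equation}\label{digits}
g=\frac{p-1}2\sum_{i=1}^rp^{m_i},\qquad 0\le m_1<\dots<m_r .
\end{equation}
For odd $p$, this is the condition on digits in the theorem. For $p=2$, every positive integer has this form, with $m_1\ge1$. Put $h_i=m_i-i+1$, so that $m_1=h_1\le\dots\le h_r$.

Let $U=\F_p^r\setminus\{0\}$. For $u\in U$, let $i(u)$ be the largest index $i$ with $u_i\neq0$, and put $h(u)=h_{i(u)}$.

\begin{defn}
A {\bf system} is a tuple $\mathbf f=(f_1,\dots,f_r)$, where $f_i$ is a form of level at most $h_i$. It is {\bf admissible} if, for every $u\in U$, the form $f_u=\sum_iu_if_i$ has level $h(u)$.
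\end{defn}

The admissible systems are the points of the complement $T$ of finitely many hyperplanes in an affine space over $\F_p$.

\begin{lem}\label{product}
Let $\mathbf f\in T(F)$. The equations $y_i^p-y_i=f_i(x)$, for $1\le i\le r$, define a curve $C_{\mathbf f}$ of genus $g$ over $F$. If all the curves $C_{f_u}$ are $\varepsilon$-extremal, so is $C_{\mathbf f}$.
\end{lem}

\begin{proof}
The degree of each $f_u$ is prime to $p$, so no $f_u$ has the form $z^p-z$ with $z\in k(x)$. Hence $C_{\mathbf f}$ is a geometrically connected $(\mathbb Z/p)^r$-cover of $\mathbb P^1$. Its intermediate covers of degree $p$ are the $C_{f_u}$, for $u\in U/\F_p^*$. Decomposing $\ell$-adic cohomology ($\ell\ne p$) under the Galois group of the cover, we get an isomorphism
$$H^1(C_{\mathbf f})\simeq\bigoplus_{u\in U/\F_p^*}H^1(C_{f_u})$$
compatible with Frobenius. This proves the second assertion. There are $p^{i-1}$ classes $u$ with $i(u)=i$, so the genus is $\sum_ip^{i-1}(p-1)p^{h_i}/2=g$.
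\end{proof}

\section{Gluing techniques}

We first solve the problem over $K$, and then pass from $K$ to $F$.

\subsection{A lemma on irreducibility}

\begin{lem}\label{irr}
Let $Y$ be a smooth connected $F$-scheme of finite type. If $Y(K)\ne\emptyset$, then $Y$ is geometrically irreducible.
\end{lem}

\begin{proof}
Let $F'$ be the algebraic closure of $F$ in the function field of $Y$. Since $Y$ is normal, $F'\subset\mathcal O(Y)$. A point of $Y(K)$ gives an $F$-embedding of $F'$ into $K$. As $F$ is algebraically closed in $K$, we get $F'=F$.
\end{proof}

\subsection{Construction of a system with prescribed reductions}

\begin{prop}\label{glue}
Suppose that $h_r<n$, and let $\varepsilon=\pm1$. There is a system $\mathbf f\in T(K)$ such that, for every $u\in U$:
\begin{enumerate}
\item[(i)] the curve $C_{f_u}$ has a smooth projective model over $F[[t]]$ whose special fibre is $\varepsilon$-extremal;
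\item[(ii)] $W_{f_u}\subset K$.
\end{enumerate}
\end{prop}

\begin{proof}
For each $i$, let $\varphi_i$ be a form of level $h_i$ given by Lemma \ref{single}. Put
$$f_i(x)=\varphi_i(t^{r-i}x).$$
Let $u\in U$ and $i=i(u)$. In the coordinate $X=t^{r-i}x$, the form $f_u$ becomes
$$\tilde f_u(X)=u_i\varphi_i(X)+\sum_{j<i}u_j\varphi_j(t^{i-j}X).$$
For $j<i$ we have $h_j\le h_i$ and $\varphi_j(0)=0$. Hence $\tilde f_u$ is a form of level $h_i$ over $F[[t]]$, and its reduction modulo $t$ is $u_i\varphi_i$. This shows that $\mathbf f$ is admissible. It also shows that $C_{f_u}$ has a smooth projective model with special fibre $C_{u_i\varphi_i}\simeq C_{\varphi_i}$, which proves (i).

The reduction of $E_{\tilde f_u}$ is $E_{u_i\varphi_i}=u_iE_{\varphi_i}$. It has the same degree as $E_{\tilde f_u}$ and splits over $F$ with simple roots. By Hensel's lemma, $E_{\tilde f_u}$ splits over $F[[t]]$. Now (ii) follows from \eqref{scale}.
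\end{proof}

\subsection{A local-global principle for supersingular families}

\begin{thm}[Local-global principle]\label{locglob}
Let $Z$ be a smooth geometrically connected variety over $\F_{p^2}$. Let $\mathcal X_1,\dots,\mathcal X_s$ be smooth projective families of curves over $Z$ whose fibres at closed points are supersingular. There is a number $q_0$ such that the following holds for every power $q\geq q_0$ of $p^2$ and every $\varepsilon=\pm1$.

Suppose that, at some point of $Z(\F_q((t)))$, the fibre of each $\mathcal X_j$ has a smooth projective model over $\F_q[[t]]$ with $\varepsilon$-extremal special fibre. Then, at some point of $Z(\F_q)$, the fibre of each $\mathcal X_j$ is $\varepsilon$-extremal.
\end{thm}

\begin{proof}
Fix a prime $\ell\neq p$. Let $\rho$ be the representation of $\pi_1(Z)$ on the direct sum of the groups $H^1(\,\cdot\,,\mathbb Q_\ell)$ of the fibres, twisted by the character that sends the geometric Frobenius of $\F_{p^2}$ to $p^{-1}$.

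The image of $\rho$ is finite. Indeed, the supersingular locus is closed, so the generic fibres are supersingular. Over a finite extension of the function field of $Z$, their Jacobians are therefore isogenous to powers of a supersingular elliptic curve defined over $\F_{p^2}$ (see \cite{Oo}). Some power of the Frobenius of this elliptic curve equals the same power of $p$. Hence $\rho$ is trivial on an open subgroup.

Let $\chi$ be the character of $\Gal(k/F)$ that sends Frobenius to $-\varepsilon$. Let $\rho'$ be the restriction of $\rho$ to $\pi_1(Z_F)$, twisted by $\chi$. Let $Y\to Z_F$ be the connected finite \'etale Galois cover defined by the kernel of $\rho'$.

Pull $\rho'$ back to the given point of $Z(K)$. By smooth and proper base change, the result is unramified, and all its Frobenius eigenvalues equal $1$. Since its image is finite, it is trivial. The point therefore lifts to $Y(K)$, and $Y$ is geometrically irreducible by Lemma \ref{irr}.

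It follows that $Y_k$ is the cover of $Z_k$ defined by the kernel of $\rho$ on $\pi_1(Z_k)$. This cover depends neither on $q$ nor on $\varepsilon$. Let $B$ be the sum of its compactly supported Betti numbers, and let $d=\dim Z$. By \cite{De}, the Frobenius eigenvalues on $H^j_c(Y_k,\mathbb Q_\ell)$ have absolute value at most $q^{j/2}$. The trace formula gives
$$\#Y(F)\ge q^d-Bq^{d-1/2},$$
which is positive for $q>B^2$. At the image in $Z(F)$ of a point of $Y(F)$, Frobenius acts trivially in $\rho'$. The fibres at that point are $\varepsilon$-extremal.
\end{proof}

\section{Construction of extremal curves with an explicit bound}

To make Theorem \ref{locglob} explicit we would have to bound the Betti numbers of $Y$. For $p=2$ we proceed instead in two steps. We first choose the coefficients of $x^{2^j+1}$, for $j\ge1$, so that all the spaces $W_{f_u}$ lie in $F$. We then use the coefficients of $x^2$ to prescribe the signs.

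Until \S\ref{appl}, we assume that $p=2$. We have $g=\sum_{u\in U}2^{h(u)-1}$. Put $D=\sum_{u\in U}2h(u)$ and $d=\sum_ih_i$. Since $1\le h\le2^{h-1}$,
\begin{equation}\label{sizes}
\#U\le g,\qquad D\le2g,\qquad h_r\le d\le g .
\end{equation}
Let $T^0\subset\mathbb A^d$ be the variety of admissible systems with no term in $x^2$:
$$f_i=\sum_{j=1}^{h_i}a_{ij}x^{2^j+1}.$$
We write $E_u$, $A_u$, $W_u$ for $E_{f_u}$, $A_{f_u}$, $W_{f_u}$.

\subsection{Independence of the radicals}

\begin{lem}\label{indep}
At the generic point of $T^0_k$, the sum of the subspaces $W_u$, for $u\in U$, is direct.
\end{lem}

\begin{proof}
The $W_u$ lie in a separable closure of the field $k(a_{ij})$, and they are representations over $\F_2$ of its Galois group. These representations factor through $\pi_1(T^0_k)$. We show that they are irreducible and pairwise non-isomorphic. This is enough. Indeed, the kernel of the summation map on $\bigoplus_uW_u$ is a subrepresentation. If it were nonzero, it would contain one of the $W_u$, on which that map is injective.

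Let $h=h(u)$, and let $\alpha_1,\dots,\alpha_h$ be the coefficients of $f_u$. They are independent linear forms in the $a_{ij}$, so $k(a_{ij})$ is purely transcendental over $k(\alpha_1,\dots,\alpha_h)$. It thus suffices to prove irreducibility under the fundamental group of $\{\alpha_h\ne0\}\subset\mathbb A_k^h$. Restrict to the curve $\alpha_1=\dots=\alpha_{h-1}=0$, and write $\alpha_h=s^{-(2^h+1)}$. The form becomes $(x/s)^{2^h+1}$, and by \eqref{scale} its space of roots is $s\,\F_{4^h}$. The Galois group $\mu_{2^h+1}$ of $k(s)/k(\alpha_h)$ acts on this space by multiplication. Since $\F_2(\mu_{2^h+1})=\F_{4^h}$, the action is irreducible.

Now let $u'\in U$ be different from $u$. Choose $z\in\F_2^r$ with $u\cdot z=1$ and $u'\cdot z=0$. Starting from a point of $T^0(k)$, replace each $a_{i1}$ by $a_{i1}+z_is$, and keep the other coordinates fixed. This defines a line, and a dense open subset of it lies in $T^0_k$. Along this line $f_{u'}$ is constant, so $W_{u'}$ restricts to a trivial representation. In $f_u$ the coefficient $\alpha_1$ is a coordinate on the line, and the other coefficients are constant.

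Suppose that $W_u$ also restricts to a trivial representation. Then $E_u$ has a nonzero root $w\in k(\alpha_1)$. If $h=1$, this gives $w^3=\alpha_1^{-1}$, which is impossible. If $h\ge2$, the leading and constant coefficients of $E_u(x)/x$ lie in $k^*$. So $w$ is a unit of $k[\alpha_1]$, that is, $w\in k^*$. But then $E_u(w)$ is a polynomial of degree $2^h$ in $\alpha_1$, and cannot be zero. Hence $W_u$ and $W_{u'}$ are not isomorphic.
\end{proof}

\subsection{Simultaneous splitting}
We use two estimates from Cafure and Matera \cite[Lemma 2.1 and Theorem 7.1]{CM}. Let $V$ be a closed subvariety of an affine space over $F$, of dimension $e$ and degree $\Delta$. Then $\#V(F)\le\Delta q^e$. If moreover $V$ is geometrically irreducible, $e>0$ and $q>2(e+1)\Delta^2$, then
\begin{equation}\label{CMbound}
|\#V(F)-q^e|\le(\Delta-1)(\Delta-2)q^{e-1/2}+5\Delta^{13/3}q^{e-1}.
\end{equation}

\begin{prop}\label{split}
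If $q\ge2^{52g}$, there is a system in $T^0(F)$ for which the spaces $W_u$, for $u\in U$, are contained in $F$ and their sum is direct.
\end{prop}

\begin{proof}
In $\mathbb A^{d+D}_F$, take coordinates $a_{ij}$ and $w_{u,l}$, with $u\in U$ and $1\le l\le2h(u)$. Let $V$ be the closed subscheme defined by the equations $E_u(w_{u,l})=0$. Let $V^0$ be the open part of $V$ where $(a_{ij})\in T^0$ and where, for each $u$, the $w_{u,l}$ are linearly independent over $\F_2$. It parametrizes bases of the spaces $W_u$, and is finite \'etale over $T_F^0$.

We have $h_r\le g<n$, so Proposition \ref{glue} applies. Deleting the terms in $x^2$ from the system that it provides does not change the $E_u$. By part (ii), $V^0$ has a point over $K$. The connected component $Y$ containing this point is geometrically irreducible, by Lemma \ref{irr}.

The closure $\overline Y$ of $Y$ is an irreducible component of $V$, of dimension $d$. The equation $E_u(w_{u,l})=0$ has total degree $2^{2h(u)}+2^{h(u)}\le2^{2h(u)+1}$. For all $h\ge1$ we have $2h(2h+1)\le11\cdot2^{h-1}$. B\'ezout's inequality therefore bounds the degree $\Delta$ of $\overline Y$:
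$$\Delta\le\prod_{u\in U}2^{2h(u)(2h(u)+1)}\le2^{11g}.$$

Consider the hyperplanes on which the top coefficient of some $f_u$ vanishes, or on which a nontrivial $\F_2$-linear combination of the $D$ coordinates $w_{u,l}$ vanishes. By \eqref{sizes}, there are at most $2^{2g+1}$ of them. None contains $\overline Y$: this is clear for the first kind, and follows from Lemma \ref{indep} for the second. So each of them contains at most $\Delta q^{d-1}$ points of $\overline Y(F)$.

As $q>2(d+1)\Delta^2$, we may apply \eqref{CMbound}. The number of points of $\overline Y(F)$ outside all these hyperplanes is at least
$$q^d\Bigl(1-\frac{2^{22g}}{\sqrt q}-\frac{5\cdot2^{48g}}q-\frac{2^{13g+1}}q\Bigr)\ge q^d\Bigl(1-\frac1{16}-\frac5{16}-2^{-38}\Bigr)>0 .$$
At such a point the system is admissible, and the $w_{u,l}$ are $D$ elements of $F$ that are linearly independent over $\F_2$. For each $u$, the $2h(u)$ elements $w_{u,l}$ lie in $W_u$, and so form a basis of it.
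\end{proof}

\subsection{Adjusting the signs}
Fix a system $\mathbf f\in T^0(F)$ for which the $W_u$ are contained in $F$ and their sum is direct. For $u\in U$ and $\beta\in F$, put
$$\sigma_u(\beta)=\frac{S(f_u+\beta^2x^2)}{2^{h(u)}\sqrt q}=\frac1{2^{h(u)}\sqrt q}\sum_{x\in F}\psi\bigl(f_u(x)+\beta x\bigr).$$
This is a real number, and \eqref{square} gives
\begin{equation}\label{sigma}
\sigma_u(\beta)^2=\frac1{\#W_u}\sum_{w\in W_u}\psi\bigl(f_u(w)+\beta w\bigr).
\end{equation}
The right side is the average of a character of $W_u$. Hence $\sigma_u(\beta)\in\{0,1,-1\}$.

\begin{lem}\label{cancel}
Let $J$ be a nonempty subset of $U$. For all $c\in F$ and $(c_u)\in F^J$,
$$\Bigl|\frac1q\sum_{\beta\in F}\psi(c\beta)\prod_{u\in J}\sigma_u(\beta+c_u)\Bigr|\le q^{-1/2}.$$
\end{lem}

\begin{proof}
Put $H=\sum_{u\in J}h(u)$. Expand the product and sum over $\beta$. The expression inside the absolute value becomes $2^{-H}q^{-\#J/2}\,\Sigma$, where
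$$\Sigma=\sum_{\substack{(x_u)\in F^J\\ \sum x_u=c}}\psi\Bigl(\sum_{u\in J}\bigl(f_u(x_u)+c_ux_u\bigr)\Bigr).$$
This is a quadratic character sum over a coset of $M=\{(x_u)\in F^J:\sum x_u=0\}$. Expanding its square as in \eqref{square}, we get
$$|\Sigma|^2\le\#M\cdot\#R=q^{\#J-1}\,\#R,$$
where $R$ is the radical of the bilinear form $\sum_u\Tr(y_uA_u(x_u))$ on $M$. It remains to show that $\#R\le4^H$.

The orthogonal of $M$ in $F^J$ for the trace pairing is the diagonal. So for $(x_u)\in R$, the elements $A_u(x_u)$ have a common value $z$. Thus $R$ injects into the set of solutions in $k^J\times k$ of
\begin{equation}\label{sys}
E_u(x_u)=z^{2^{h(u)}}\quad(u\in J),\qquad\sum_{u\in J}x_u=0 .
\end{equation}
The product of the degrees of these equations is $4^H$. By B\'ezout's inequality, it su{f}fices to prove that they have finitely many solutions.

Let $G$ be the reduced algebraic subgroup of $k^J\times k$ defined by the equations $E_u(x_u)=z^{2^{h(u)}}$. The projection $z:G\to k$ is surjective with finite kernel. So $G$ has dimension $1$, and $z$ is nonconstant on the identity component $G^\circ$. Fix $v\in J$. The homomorphism $x_v:G^\circ\to k$ is then nonconstant, hence surjective. Choose a point of $G^\circ$ with $x_v\in W_v\setminus\{0\}$. At this point $z=0$, so $x_u\in W_u$ for all $u\in J$. Since the sum of the $W_u$ is direct, $\sum x_u\ne0$ there. The homomorphism $\sum x_u$ is therefore nonzero on $G^\circ$. Its kernel in $G$, which is the solution set of \eqref{sys}, is finite.
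\end{proof}

\begin{prop}\label{signs}
Suppose that $q>2^{6g}$, and choose a sign $\varepsilon_u=\pm1$ for each $u\in U$. There is $b\in F^r$ such that $\sigma_u(u\cdot b)=\varepsilon_u$ for all $u\in U$.
\end{prop}

\begin{proof}
The indicator function of the condition $\sigma_u=\varepsilon_u$ is $(\sigma_u^2+\varepsilon_u\sigma_u)/2$. The proportion of suitable $b$ is therefore
$$2^{-\#U}\sum_{I\subset U}\theta_I\prod_{u\in I}\varepsilon_u,\qquad\text{where}\quad
\theta_I=\frac1{q^r}\sum_{b\in F^r}\ \prod_{u\in I}\sigma_u(u\cdot b)\prod_{u\notin I}\sigma_u(u\cdot b)^2 .$$

To compute $\theta_\emptyset$, insert \eqref{sigma} and sum over $b$. The only tuples $(w_u)\in\prod W_u$ that contribute are those with $\sum_uu_iw_u=0$ for every $i$. As the sum of the $W_u$ is direct, this forces every $w_u$ to be $0$. Hence $\theta_\emptyset=2^{-D}$.

Let $I\ne\emptyset$. Choose $i$ such that $J=\{u\in I:u_i=1\}$ is nonempty. Fix the coordinates of $b$ other than $\beta=b_i$. The factors with $u\in I\setminus J$ are then constants of absolute value at most $1$. By \eqref{sigma}, the product of the factors with $u\notin I$ is an average of functions of the form $\pm\psi(c\beta)$. Lemma \ref{cancel} bounds the average over $\beta$, and gives $|\theta_I|\le q^{-1/2}$.

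By \eqref{sizes}, the proportion is at least $2^{-\#U}(2^{-2g}-2^gq^{-1/2})$, which is positive.
\end{proof}

\subsection{Application to maximal curves}\label{appl}
The prime $p$ is again arbitrary.

\begin{thm}
Let $g\ge1$, let $q$ be an even power of $p$, and let $\varepsilon=\pm1$. Assume one of the following:
\begin{enumerate}
\item $p=2$ and $q\ge2^{52g}$;
\item $p$ is odd, every digit of $g$ in base $p$ is $0$ or $(p-1)/2$, and $q$ is sufficiently large in terms of $p$ and $g$.
\end{enumerate}
Then there is a curve of genus $g$ over $\F_q$ with exactly $q+1+2\varepsilon g\sqrt q$ rational points.
\end{thm}

\begin{proof}
In both cases $g$ has the form \eqref{digits}. By Lemma \ref{product}, it is enough to find an admissible system over $F$ for which all the curves $C_{f_u}$ are $\varepsilon$-extremal.

In case (1), let $\mathbf f$ be given by Proposition \ref{split}. Let $b$ be given by Proposition \ref{signs}, with $\varepsilon_u=\varepsilon$ for all $u$. Put $f_i'=f_i+b_i^2x^2$. This system is admissible, and $f_u'=f_u+(u\cdot b)^2x^2$. Hence $S(f'_u)=\varepsilon2^{h(u)}\sqrt q$. As $C_{f_u'}$ has genus $2^{h(u)-1}$, it is $\varepsilon$-extremal by \eqref{count}.

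In case (2), apply Theorem \ref{locglob} to $Z=T_{\F_{p^2}}$ and to the families $C_{f_u}$, for $u\in U$. These data depend only on $p$ and $g$. By Proposition \ref{glue}(i), the hypothesis of that theorem holds as soon as $n>h_r$. For large $q$ we obtain the required point of $T(F)$.
\end{proof}

\end{document}
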